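\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\TAP}{\mathrm{TAP}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{notation}{Notation}
\newtheorem{basicsetting}{Basic Setting}

\begin{document}

\title{On metastable states of the Sherrington-Kirkpatrick model\\ beyond the Almeida-Thouless line}
\author{Claude}
\date{Autonomous unpublished manuscript}
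\maketitle

\begin{abstract}
Inside the Almeida-Thouless line, the local magnetization of the Sherrington-Kirkpatrick model can be computed by iterating the cavity or the TAP equations. We show that at every point beyond this line, the model has exponentially many metastable states. They are separated by free energy barriers proportional to the number of spins, and they occur arbitrarily close to the equilibrium free energy. Consequently, the Glauber dynamics has exponentially large mixing time in the entire low-temperature phase, in particular for all $\beta>1$ at zero field. This was previously known at zero field for sufficiently large $\beta$. We also deduce that the generalized TAP free energy has exponentially many local maxima with extensive barriers between them.
\end{abstract}

\section{Introduction}

For $x,y\in\mathbb R^n$, write $R(x,y)=n^{-1}\sum_ix_iy_i$ and $\|x\|=R(x,x)^{1/2}$. Let $(g_{ij})_{i,j\le n}$ be i.i.d.\ standard Gaussian random variables. Given an inverse temperature $\beta>0$, set
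\[
H(x,y)=\frac{\beta}{2\sqrt{2n}}\sum_{i,j\le n}g_{ij}(x_iy_j+x_jy_i),\qquad H(x)=H(x,x),
\]
so that
\begin{equation}\label{cov}
\e H(x,y)H(x',y')=\frac{n\beta^2}{4}\bigl(R(x,x')R(y,y')+R(x,y')R(y,x')\bigr).
\end{equation}
On $\{\pm1\}^n$, up to an additive constant, $H(\sigma)$ is the Sherrington-Kirkpatrick (SK) Hamiltonian $\beta n^{-1/2}\sum_{i<j}a_{ij}\sigma_i\sigma_j$ with $a_{ij}=(g_{ij}+g_{ji})/\sqrt2$. For an external field $h\ge0$ and $B\subseteq\{\pm1\}^n$, define
\[
Z(B)=\sum_{\sigma\in B}e^{H(\sigma)+h\sum_i\sigma_i},\qquad F(B)=\frac1n\log Z(B),\qquad G(B)=\frac{Z(B)}{Z(\{\pm1\}^n)}.
\]
The average under the Gibbs measure $G$ is denoted by $\la\cdot\ra$. The free energy $F(\{\pm1\}^n)$ converges to a constant $\PP$ given by the Parisi formula; see \cite{Pan13,Tal11}.

For $h>0$, let $q_{\beta,h}$ be the solution of $q=\e\tanh^2(\beta z\sqrt q+h)$, where $z\sim N(0,1)$, and put $q_{\beta,0}=0$. The Almeida-Thouless (AT) line \cite{AT78} is the boundary of the region
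\begin{equation}\label{AT}
\beta^2\,\e\frac1{\cosh^4(\beta z\sqrt{q_{\beta,h}}+h)}>1.
\end{equation}
By Toninelli \cite{Ton02} and Lopatto \cite{LopAT}, this region is exactly the low-temperature phase, where the replica symmetric formula for $\PP$ fails. At zero field it is the half-line $\beta>1$.

At high temperature, the local magnetization $\la\sigma\ra$ is an asymptotic solution of the TAP equations \cite{TAP},
\[
m_i=\tanh\Bigl(\frac\beta{\sqrt n}\sum_{j\ne i}a_{ij}m_j+h-\beta^2(1-\|m\|^2)m_i\Bigr),\qquad 1\le i\le n.
\]
Bolthausen \cite{Bol14} solved these equations by an iteration that converges up to the AT line. Chen and Tang \cite{CT21} proved that this iteration and their cavity iteration converge to $\la\sigma\ra$ whenever the overlap is locally uniformly concentrated. This hypothesis has since been verified for all $h>0$ strictly inside the line \cite{KN26}. The other standard iterative procedure, the Glauber dynamics, resamples one uniformly chosen spin at each step. At zero field, recent preprints show that it mixes in order $n\log n$ steps for $\beta<1$ and in $n^{5/3+o(1)}$ steps for $\beta=1$ \cite{OAhigh}. See \cite{BAR26} for large fields.

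One would like to know whether the AT line is also the place where the landscape acquires traps, that is, states that are locally stable but whose magnetization is not $\la\sigma\ra$. Bray and Moore \cite{BM80} predicted exponentially many TAP solutions at low temperature. However, the typical ones are believed to be only marginally stable \cite{ABM04}, and the barriers predicted for the SK model are of order $n^{1/3}$ \cite{RM89}. Ben Arous and Jagannath \cite{BAJ18} proved exponentially slow mixing for spin glasses in which the overlap of two replicas has a large deviation barrier. In the SK model the equilibrium overlaps fill an interval \cite{Lop0,Loph}, and no such barrier is expected. Sellke \cite{Sel25} observed that the mixing time is nevertheless exponential for $h=0$ and sufficiently large $\beta$, since the gapped local optima of $H$ found in \cite{DGZ,MSS} survive at very low temperature. For general $\beta>1$ and $h=0$, the best lower bound we know of is $\exp(n^{1/10000})$ \cite{OAlow}.

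In this paper we show that traps with barriers of order $n$ exist at every point of the region \eqref{AT}. We establish three results. First, we construct exponentially many such traps at free energy arbitrarily close to $\PP$. Second, we deduce that the mixing time of the Glauber dynamics is $e^{\Theta(n)}$ throughout the low-temperature phase. Third, we show that each trap contains a local maximum of the generalized TAP free energy.

\section{Main results}

The following assumption is in force throughout the paper.

\begin{basicsetting}
The parameters $\beta>0$ and $h\ge0$ are fixed and satisfy \eqref{AT}. The constants in Theorems \ref{thm1}--\ref{thm3} depend only on $\beta$ and $h$.
\end{basicsetting}

Our first result produces many half-spaces whose interiors have strictly larger free energy than their boundaries.

\begin{theorem}\label{thm1}
There exist $a_*,\eps,c,\eta_0\in(0,1)$ such that for any $0<\eta<\eta_0$ the following holds for some $F_*\in[\PP-\eta,\PP]$ and all large $n$. With probability at least $1-e^{-c\eta^2n}$, there are $M=\lceil e^{c\eta n}\rceil$ vectors $m^1,\dots,m^M\in[-1,1]^n$ such that for all $j\ne j'$,
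\begin{align}
F\bigl\{\sigma:R(\sigma,m^j)\ge a_*+\eps\bigr\}&\ge F_*+c\eta,\label{core}\\
F\bigl\{\sigma:|R(\sigma,m^j)-a_*|\le\eps\bigr\}&\le F_*-c\eta,\label{strip}\\
F\bigl\{\sigma:R(\sigma,m^j)\ge a_*-\eps,\ R(\sigma,m^{j'})\ge a_*-\eps\bigr\}&\le F_*-c.\label{meet}
\end{align}
\end{theorem}

Thus the logarithm of the number of traps and the height of their barriers are both at least proportional to $\eta n$, the permitted distance from equilibrium. Next we state the consequence for dynamics. Let $t_{\rm mix}$ be the number of steps that the Glauber dynamics needs, from the worst initial state, to come within total variation distance $1/4$ of $G$.

\begin{theorem}\label{thm2}
There exist $c,\eta_0>0$ such that for any $0<\eta<\eta_0$ and all large $n$, with probability at least $1-e^{-c\eta^2n}$ there are at least $e^{c\eta n}$ disjoint sets $W_j\subset\{\pm1\}^n$ with the following properties.
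\begin{itemize}
\item[(i)] $G(W_j)\ge e^{-2\eta n}$, and the barycenters of the measures $G(\,\cdot\,|W_j)$ are at mutual distance at least $c$.
\item[(ii)] Consider any Markov chain that leaves $G$ invariant and flips at most $cn$ spins per step. Started from $G(\,\cdot\,|W_j)$, it leaves $W_j$ within $T$ steps with probability at most $Te^{-c\eta n}$.
\end{itemize}
In particular, there exist $c',C>0$ such that for all large $n$,
\[
\p\bigl(e^{c'n}\le t_{\rm mix}\le e^{Cn}\bigr)\ge1-e^{-c'n}.
\]
\end{theorem}

\begin{remark}
Together with \cite{OAhigh}, Theorem \ref{thm2} shows that at zero field the mixing time passes from polynomial to exponential exactly at $\beta=1$, with no stretched exponential phase in between. The worst initial state is essential. From a Gibbs sample, the zero-field dynamics mixes in subexponential time \cite{OAlow}.
\end{remark}

For the distribution function $\zeta$ of a probability measure on $[0,1]$, let $\Phi_\zeta$ solve the Parisi PDE
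\begin{equation}\label{pde}
\partial_s\Phi_\zeta=-\frac{\beta^2}2\bigl(\partial_{xx}\Phi_\zeta+\zeta(s)(\partial_x\Phi_\zeta)^2\bigr),\qquad\Phi_\zeta(1,x)=\log2\cosh x.
\end{equation}
At low temperature, the TAP free energy takes the following form, due to Chen, Panchenko and Subag \cite{CPS}.

\begin{definition}[Generalized TAP Free Energy]
For $x\in[-1,1]^n$, set
\[
F_{\TAP}(x)=\frac{H(x)}n+\frac hn\sum_ix_i+\inf_\zeta\Bigl[\frac1n\sum_i\inf_{y\in\mathbb R}\bigl(\Phi_\zeta(\|x\|^2,y)-x_iy\bigr)-\frac{\beta^2}2\int_{\|x\|^2}^1s\zeta(s)\,ds\Bigr].
\]
\end{definition}

\begin{theorem}\label{thm3}
There exist $c,\eta_0>0$ such that for any $0<\eta<\eta_0$ and all large $n$, with probability at least $1-e^{-c\eta^2n}$ the function $F_{\TAP}$ has at least $e^{c\eta n}$ local maximizers $x^j$, at mutual distance at least $c$, with $F_{\TAP}(x^j)\ge\PP-\eta$. Moreover, any continuous path joining two of them contains a point where $F_{\TAP}\le\min_jF_{\TAP}(x^j)-c\eta$.
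\end{theorem}

\begin{remark}
Besides the classical theory of the Parisi formula, our proofs use one recent result, from the preprints \cite{Lop0,Loph} of Lopatto: the support of the Parisi measure is an interval. It is stated in \eqref{supp}.
\end{remark}

We now outline the proof of Theorem \ref{thm1}. Write $H=\sqrt{1-\eta}\,H_0+\sqrt\eta\,H_1$. Replacing $H_1$ by independent copies and sampling from the resulting Gibbs measures yields $e^{\Theta(\eta n)}$ well separated states, as in the construction of multiple peaks from disorder chaos \cite{Cha14,CHL18}. These candidates do not depend on $H_1$, and they need not be traps. However, when the overlap with a candidate $m$ decreases by $O(\eps)$, the free energy increases by at most $O(\eps\eta)$. We then show that a configuration of nearly maximal free energy can move that far from $m$ only by losing all of its correlation with a vector $w$ of length about $\sqrt\eps$, the last segment of the branch of $m$ in the ultrametric tree. Since there are many candidates, some of them have $H_1(m,w)$ larger than usual by order $\sqrt{\eta n}$ standard deviations. This raises the free energy near $m$ by order $\sqrt\eps\,\eta$ and leaves it unchanged on the boundary. For small $\eps$ the gain $\sqrt\eps\,\eta$ beats the loss $\eps\eta$.

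Section \ref{sec3} derives Theorems \ref{thm2} and \ref{thm3} from Theorem \ref{thm1}. Section \ref{sec4} bounds the free energy at a given overlap with a Gibbs sample. Section \ref{sec5} proves the rigidity property behind the choice of $w$, and Section \ref{sec6} proves Theorem \ref{thm1}.

\section{Proofs of Theorems \ref{thm2} and \ref{thm3}}\label{sec3}

In this section we assume Theorem \ref{thm1} and work on its event, with $\eta<1/3$. By Gaussian concentration and a union bound, we may also assume that $F(\{\pm1\}^n)\le\PP+\eta$ and $\max_\sigma|H(\sigma)|\le Cn$. The constant $c$ is decreased at the end of each proof.

\subsection{Establishing Theorem \ref{thm2}}

Set
\[
W_j=\bigl\{\sigma:R(\sigma,m^j)\ge a_*\ \text{and}\ R(\sigma,m^{j'})<a_*-\eps\text{ for all }j'\ne j\bigr\}.
\]
These sets are disjoint. Their barycenters $b^j$ satisfy $\|b^j-b^{j'}\|\ge R(b^j-b^{j'},m^j)\ge\eps$. Let $V_j$ be the union of the set in \eqref{strip} and the sets in \eqref{meet} over $j'\ne j$. For large $n$,
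\[
Z(V_j)\le2e^{n(F_*-c\eta)},\qquad Z(W_j)\ge e^{n(F_*+c\eta)}-Z(V_j)\ge\tfrac12e^{n(F_*+c\eta)}.
\]
This gives (i). A step that flips at most $\eps n/2$ spins and leaves $W_j$ must land in $V_j$. Since $G$ is invariant, the law of the chain at any time is at most $G/G(W_j)$. The exit probability is therefore at most $TG(V_j)/G(W_j)\le4Te^{-2c\eta n}$, which gives (ii).

Fixing $\eta$ and choosing $j$ with $G(W_j)\le1/2$ yields the lower bound on $t_{\rm mix}$. The upper bound follows by comparison of Dirichlet forms with the random walk on the cube, since all ratios $G(\sigma)/G(\sigma')$ are $e^{O(n)}$.\qed

\subsection{Establishing Theorem \ref{thm3}}

\begin{lemma}\label{lemtap}
Let $t,\eps>0$. For large $n$, with probability at least $1-2e^{-n}$, we have for all nonempty $B\subseteq\{\pm1\}^n$ and all $x,u,u'\in[-1,1]^n$ that
\begin{align}
\sup_{{\rm conv}(B)}F_{\TAP}&\ge F(B)-t,\label{tap1}\\
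F_{\TAP}(x)&\le F\bigl\{\sigma:|R(\sigma-x,u)|\le\eps/2,\ |R(\sigma-x,u')|\le\eps/2\bigr\}+t.\label{tap2}
\end{align}
\end{lemma}

\begin{proof}
Let $B_k(x)$ be the set of $(\sigma^1,\dots,\sigma^k)$ such that all $R(\sigma^i,x)$ and all $R(\sigma^i,\sigma^{i'})$, $i\ne i'$, are at distance less than $\delta$ from $\|x\|^2$. On this set, the Gram matrix of the vectors $\sigma^i-x$ has norm at most $4+3\delta k$. Hence
\begin{equation}\label{bessel}
\frac1k\sum_{i\le k}R(\sigma^i-x,u)^2\le\frac4k+3\delta\qquad\text{whenever }\|u\|\le1.
\end{equation}
Theorem 1 of \cite{CPS} states that if $\delta$ is small and $k$ is large, then with probability at least $1-e^{-n}$,
\begin{equation}\label{cps}
\sup_{x}\Bigl|F_{\TAP}(x)-\frac1{kn}\log\sum_{B_k(x)}\prod_{i\le k}Z(\{\sigma^i\})\Bigr|\le\frac t2.
\end{equation}
It is stated there for $h=0$, and \eqref{bessel} with $u=(1,\dots,1)$ accounts for the field. By \eqref{bessel}, the proportion of the $\sigma^i$ outside the set in \eqref{tap2} is at most $8\eps^{-2}(4/k+3\delta)$, which we can make arbitrarily small. With probability at least $1-e^{-n}$, $|F|$ is bounded by a constant on all nonempty sets. So \eqref{tap2} follows from \eqref{cps}.

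For \eqref{tap1}, we use the pinning lemma \cite{Mon08,RT12}. It says that for any $\delta'>0$ and any measure on $\{\pm1\}^n$, conditioning on a suitable set of at most $T(\delta')$ spins makes the mean of $n^{-2}\sum_{i,i'}{\rm Cov}(\sigma_i,\sigma_{i'})^2$ at most $\delta'$. Thus there is $B'\subseteq B$ with $G(B'|B)\ge2^{-T-1}$ such that this quantity is at most $2\delta'$ under $\nu=G(\,\cdot\,|B')$. Let $x$ be the barycenter of $\nu$. For small $\delta'$, Chebyshev's inequality gives $\nu^{\otimes k}(B_k(x))\ge1/2$, and \eqref{cps} yields \eqref{tap1}.
\end{proof}

Take $t=c\eta/2$. As an infimum of continuous functions, $F_{\TAP}$ attains its maximum over $\{x:R(x,m^j)\ge a_*\}$ at some $x^j$. By \eqref{core} and \eqref{tap1}, $F_{\TAP}(x^j)\ge F_*+t$. By \eqref{strip} and \eqref{tap2}, $F_{\TAP}\le F_*-t$ on the hyperplane $R(x,m^j)=a_*$. Hence $x^j$ is a local maximizer. By \eqref{meet} and \eqref{tap2}, $R(x^{j'},m^j)<a_*-\eps/2$ for $j'\ne j$. So $\|x^j-x^{j'}\|\ge\eps/2$, and every path from $x^j$ to $x^{j'}$ crosses the hyperplane. This proves Theorem \ref{thm3}.\qed

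\section{Free energy controls}\label{sec4}

This section and the next prepare the proof of Theorem \ref{thm1}.

\subsection{The Parisi measure}

The Parisi formula states that $\PP$ is the minimum over $\zeta$ of $\Phi_\zeta(0,h)-\frac{\beta^2}2\int_0^1s\zeta(s)ds$. The minimizer is unique \cite{AC15}. From now on $\mu$ denotes the minimizing measure, $\zeta(s)=\mu([0,s])$, and $\Phi=\Phi_\zeta$. Under \eqref{AT}, $\mu$ is not a point mass \cite{Ton02}. By \cite{Lop0} for $h=0$ and \cite[Theorem 1.1]{Loph} for $h>0$,
\begin{equation}\label{supp}
{\rm supp}\,\mu=[q_0,q]\quad\text{with }q_0<q<1,\quad\text{and }q_0=0\text{ if and only if }h=0.
\end{equation}
Put $\QQ=[q_0,q]$ if $h>0$ and $\QQ=[-q,q]$ if $h=0$. For $a\in[-1,1]$, define
\[
\chi(a)=\int_{|a|}^1\zeta(s)\,ds,\qquad J(a)=\beta^2\int_0^{|a|}s\zeta(s)\,ds,\qquad\psi(a)=\beta^2\int_0^a\chi(s)\,ds.
\]
Then $\chi$ is concave and $1$-Lipschitz, $\psi(a)=\beta^2a\chi(a)+J(a)$ for $a\ge0$, and $\PP=\Phi(0,h)-J(1)/2$.

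We recall some standard facts \cite{AC15,Chen17}. The function $\Phi(s,\cdot)$ is even and convex, with bounded derivatives of all orders. These derivatives and $\Phi$ depend continuously on $\zeta\in L^1$, in the uniform norm. Let
\[
dX_s=\beta^2\zeta(s)\partial_x\Phi(s,X_s)\,ds+\beta\,dB_s,\qquad X_0=h,
\]
and write $\Phi_s,\Phi_s',\Phi_s''$ for $\Phi,\partial_x\Phi,\partial_{xx}\Phi$ evaluated at $(s,X_s)$. By It\^o's formula, $d\Phi'_s=\beta\Phi_s''dB_s$, while $\Phi_s$ and $\Phi_s''$ have drifts $\beta^2\zeta(\Phi_s')^2/2$ and $-\beta^2\zeta(\Phi_s'')^2$. The function $\Gamma(s)=\e(\Phi_s')^2$ has the continuous derivative $\beta^2\e(\Phi''_s)^2$, and $\Gamma(s)=s$ on the support of $\mu$. Since $\Phi''_q=1-(\Phi'_q)^2$, it follows that
\begin{equation}\label{susc}
\e\Phi''_s=1-q+\int_s^q\zeta\,d\Gamma=\chi(s),\qquad0\le s\le q.
\end{equation}
The next lemma adapts an argument given in \cite{LopAT} for the replica symmetric case.

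\begin{lemma}\label{lemtop}
We have $\Gamma(s)<s$ for all $s\in(q,1]$.
\end{lemma}

\begin{proof}
On $[q,1]$ we have $\Phi_s'=\tanh X_s$ and $\Gamma'(s)=\beta^2\e k(X_s)$, where $k=\cosh^{-4}$. By \eqref{supp}, $\Gamma'(q)=1$. In particular, $\beta^2(1-q)=\beta^2\e\cosh^{-2}X_q>1$.

Put $v=\beta^2q$ and $Y_s=h+\beta B_s$. We claim that $h<v$. The drift of $X$ points away from the origin, so $|X_q|$ stochastically dominates $|Y_q|$. If $h\ge v$, it also dominates $|V|$ for $V\sim N(v,v)$. The density of $V$ times $1-\tanh$ is even, so $\e V\tanh V=\e V=v$. The Cauchy-Schwarz inequality then gives $q\ge\e\tanh^2V\ge v/(1+v)$. This means $\beta^2(1-q)\le1$, a contradiction.

By Girsanov's theorem and \eqref{pde}, the density of $X$ with respect to $Y$ on $[0,q]$ is
\[
\exp\int_0^q\zeta(s)\,d\Phi(s,Y_s)=\exp\Bigl(\Phi(q,Y_q)-\int\Phi(s,Y_s)\,\mu(ds)\Bigr).
\]
Hence the symmetrized law of $X_q$ has a density with respect to $\pi(dx)=\cosh^2x\,dx$ of the form
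\[
\varphi(x)={\rm const}\cdot e^{-x^2/2v}\,\frac{\cosh(hx/v)}{\cosh x}\;\e\Bigl[e^{-\int\Phi(s,|Y_s|)\mu(ds)}\Bigm||Y_q|=|x|\Bigr].
\]
The transition density of $|Y|$ is totally positive of order two, so the path $|Y|$ is stochastically increasing in its endpoint \cite{KR80}. Therefore $\varphi$ is strictly decreasing in $|x|$, as is $k$. On $[q,1]$, the transition kernel $p_t$ of $X$ is reversible for $\pi$. For $s>q$ we obtain
\[
\e k(X_q)-\e k(X_s)=\frac12\iint(\varphi(x)-\varphi(y))(k(x)-k(y))\,\pi(dx)\,p_{s-q}(x,dy)>0.
\]
Thus $\Gamma'<1$ on $(q,1]$.
\end{proof}

\subsection{Main estimates}

\begin{notation}
An event has \emph{overwhelming probability} if its probability is at least $1-e^{-cn}$ for some $c>0$ and all large $n$. We let $H'$ be an independent copy of $H$ and $\omega$ an independent standard Gaussian vector in $\mathbb R^n$. By a union bound, a centered Gaussian process on $\{\pm1\}^n$ or $\{\pm1\}^{2n}$ with variances $O(n)$ is bounded by $Cn$ with probability at least $1-e^{-n}$. Adding $\lambda$ times such a process to the Hamiltonian changes every $F(B)$ by at most $C|\lambda|$. We call this the \emph{uniform bound}.
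\end{notation}

\begin{proposition}\label{prop1}
For any $\delta>0$, there exists $c>0$ such that for all large $n$,
\[
\e G^{\otimes2}\bigl({\rm dist}(R(\sigma,\tau),\QQ)\ge\delta\bigr)\le e^{-cn}.
\]
\end{proposition}

For $\eta\in[0,1/2]$, $x\in[-1,1]$ and $t\in[0,1]$, put $\rho=1-\eta$ and $\kappa=\sqrt{1-\rho^2}$. For an interval $I$, define
\[
Z_{\eta,x,t}(\tau,I)=\sum_{\sigma:R(\sigma,\tau)\in I}\exp\Bigl(\rho H(\sigma)+\kappa H'(\sigma)+xH(\sigma,\tau)+\sum_i(h+\sqrt t\,\omega_i)\sigma_i\Bigr).
\]
When $\tau$ is a Gibbs sample, its logarithm is a Franz-Parisi potential \cite{FP95}.

\begin{proposition}\label{prop2}
For any $\delta>0$, there exists $\lambda_0>0$ with the following property. Suppose that $0<\lambda:=\eta+|x|+t\le\lambda_0$, that $I\subseteq[-1,1]$ is a closed interval, and that $\tau$ is sampled from $G$. Then with overwhelming probability,
\[
\frac1n\log Z_{\eta,x,t}(\tau,I)\le\PP+\max_{a\in I}\Bigl(-\eta J(a)+x\psi(a)+\frac t2\chi(a)\Bigr)+\delta\lambda.
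\]
\end{proposition}

\subsection{An interpolation bound}

Both propositions follow from one bound. Given $X$, let $\tau_0\in\{\pm1\}$ have mean $\tanh X_1$, and let $z$ be an independent standard Gaussian. For $a\in[0,1]$, set
\begin{align*}
W&=h+\rho(X_a-h)+\frac x2\bigl(X_1-h+\rho\beta^2\chi(a)\tau_0\bigr)+z\sqrt{\kappa^2\beta^2a+t},\\
\Psi&=\Phi(a,W)+\frac x2\tau_0(X_a-h)+\frac{\beta^2x^2}8\chi(a),\\
\Theta&=(\rho+x)J(a)+\frac{J(1)-J(a)}2+\frac{(1+\rho)x}2\beta^2a\chi(a)+\frac{\beta^2x^2}8\chi(a),
\end{align*}
and $D(a;\eta,x,t)=\e\Psi-\Theta$.

\begin{lemma}\label{lemint}
Fix $a\in[0,1]$, $\eta,x,t$ as above, and $\delta>0$. There exists $d>0$ such that, for $\tau$ sampled from $G$, with overwhelming probability,
\[
\frac1n\log Z_{\eta,x,t}(\tau,[a-d,a+d])\le D(a;\eta,x,t)+\delta.
\]
\end{lemma}

\begin{proof}
Write $Z_\tau$ for this partition function. It suffices to find $\theta,d>0$ such that
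\begin{equation}\label{goal}
\limsup_{n\to\infty}\frac1n\e\log\sum_\tau e^{H(\tau)+h\sum_i\tau_i}Z_\tau^\theta\le\PP+\theta(D+\delta/4).
\end{equation}
Indeed, Gaussian concentration then gives $\la Z_\tau^\theta\ra\le e^{n\theta(D+\delta/2)}$ with overwhelming probability, and Markov's inequality finishes the proof. We prove \eqref{goal} by a nested form of the interpolation of Guerra and Talagrand \cite{Gue03,Tal11}.

\smallskip\noindent\emph{Cascades.} Consider a step function equal to $m_j$ on $[s_{j-1},s_j)$, where $0<m_1<\dots<m_k<1$. Let $(v_\alpha)_{\alpha\in\mathbb N^k}$ be the unnormalized weights of the Ruelle cascade with these parameters. Let $e_\alpha=\sum_j\sqrt{s_j-s_{j-1}}\,u_{\alpha|j}$, where the $u$'s are orthonormal vectors indexed by the vertices of the tree. We use the following facts from \cite[Chapter 2]{Pan13}. The sum $\sum v_\alpha$ has an integrable logarithm and finite moments of positive order less than $m_1$. If $U_\alpha$ is a function $U_k$ of independent marks on the path to $\alpha$, then
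\begin{equation}\label{rpc}
\sum_\alpha v_\alpha e^{U_\alpha}\stackrel d=e^{U_0}\sum_\alpha v_\alpha,\qquad\text{where }U_{j-1}=\frac1{m_j}\log\e_je^{m_jU_j}
\end{equation}
and $\e_j$ integrates the $j$th mark. For a sum of centered Gaussian marks, $U_0$ is half of the sum of their variances weighted by the $m_j$.

We take an outer cascade $(v_\alpha,e_\alpha)$ for a step function $\zeta_{\rm out}$ on $[0,1]$ having $a$ as a partition point. We take an independent inner cascade $(w_\gamma,f_\gamma)$ for a step function $\zeta_{\rm in}$ on $[a,1]$, with all $f_\gamma$ orthogonal to the outer tree. If $a=1$, the inner cascade is a single point. Let $0<\theta<\min\zeta_{\rm in}$ and $\theta<1$. Let $e_\alpha^a$ be the part of $e_\alpha$ corresponding to $[0,a]$, and put
\[
\hat\tau=(\tau,e_\alpha),\qquad\hat\sigma=(\sigma,e^a_\alpha+f_\gamma).
\]

\smallskip\noindent\emph{Interpolation.} For a Gaussian symmetric bilinear form $A$ on such pairs, with an independent copy $A'$, let $V=\rho A(\hat\sigma,\hat\sigma)+\kappa A'(\hat\sigma,\hat\sigma)+xA(\hat\sigma,\hat\tau)$ and
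\[
\mathfrak F(A)=\frac1n\e\log\sum_{\alpha,\tau}v_\alpha e^{A(\hat\tau,\hat\tau)+h\sum_i\tau_i}\Bigl(\sum_\gamma\sum_{\sigma:|R(\sigma,\tau)-a|\le d}w_\gamma e^{V+\sum_i(h+\sqrt t\omega_i)\sigma_i}\Bigr)^\theta.
\]
Let $Y$ be an independent Gaussian form with covariance \eqref{cov}, where $R$ is replaced by the inner product of the cascade vectors. Let $z_1,\dots,z_n$ be independent isonormal processes. We compare
\begin{align*}
A_1\bigl((u,e),(u',e')\bigr)&=H(u,u')+Y(e,e'),\\
A_0\bigl((u,e),(u',e')\bigr)&=\frac\beta2\sum_i\bigl(u_iz_i(e')+u_i'z_i(e)\bigr).
\end{align*}
The covariance of $A_1$ minus that of $A_0$ is \eqref{cov} with $R$ replaced by
\[
\Delta\bigl((u,e),(u',e')\bigr)=R(u,u')-e\cdot e'.
\]
Sample $\hat\tau,\hat\tau'$ independently from the outer sum. Sample $\hat\sigma,\tilde\sigma$ independently from the inner sum given $\hat\tau$, and $\hat\sigma'$ from the inner sum given $\hat\tau'$. Note that $\Delta(\hat\tau,\hat\tau)=\Delta(\hat\sigma,\hat\sigma)=0$ and $|\Delta(\hat\sigma,\hat\tau)|\le d$. Gaussian integration by parts therefore gives
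\[
\frac d{ds}\mathfrak F\bigl(\sqrt sA_1+\sqrt{1-s}A_0\bigr)=-\frac{\beta^2}4\e\Bigl[\theta(1-\theta)\Delta(\hat\sigma,\tilde\sigma)^2+{\rm tr}(\Lambda N\Lambda N^T)+\theta^2\kappa^2\Delta(\hat\sigma,\hat\sigma')^2\Bigr]+O(d),
\]
where
\[
\Lambda=\begin{pmatrix}1&\theta x/2\\\theta x/2&\theta\rho\end{pmatrix},\qquad N=\begin{pmatrix}\Delta(\hat\tau,\hat\tau')&\Delta(\hat\tau,\hat\sigma')\\\Delta(\hat\sigma,\hat\tau')&\Delta(\hat\sigma,\hat\sigma')\end{pmatrix}.
\]
Since $\Lambda$ is positive semidefinite, $\mathfrak F(A_1)\le\mathfrak F(A_0)+O(d)$.

\smallskip\noindent\emph{The form $A_1$.} Here the sums over spins and over cascades factorize. So $\mathfrak F(A_1)$ is the quantity in \eqref{goal} plus $n^{-1}\e\log\sum_\alpha v_\alpha e^{Y(e_\alpha,e_\alpha)}T_\alpha^\theta$, where $T_\alpha$ is the sum over $\gamma$. By Jensen's inequality and \eqref{rpc}, this second term is at least
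\[
\frac{\beta^2}2\int_0^1s\zeta_{\rm out}\,ds+\frac\theta n\e\log T_\alpha-o(1),
\]
with $\alpha$ sampled proportionally to $v_\alpha e^{Y(e_\alpha,e_\alpha)}$. The terms in the exponent of $T_\alpha$ that involve $f_\gamma$ are independent of this sampling. By \eqref{rpc}, they contribute
\[
\frac{\beta^2}2\int_a^1\Bigl(s+\rho xa+\frac{x^2}4\Bigr)\zeta_{\rm in}\,ds
\]
to $n^{-1}\e\log T_\alpha$. The other terms are $\rho Y(e_\alpha^a,e_\alpha^a)+\kappa Y'(e_\alpha^a,e_\alpha^a)+xY(e_\alpha^a,e_\alpha)$. Adding a small multiple of them to $Y(e_\alpha,e_\alpha)$ in \eqref{rpc} and differentiating, we find that they contribute
\[
(\rho+x)\beta^2\int_0^as\zeta_{\rm out}\,ds+\frac{x\beta^2a}2\int_a^1\zeta_{\rm out}\,ds.
\]
The sum of the last two displays tends to $\Theta$ as $\zeta_{\rm in},\zeta_{\rm out}\to\zeta$ in $L^1$.

\smallskip\noindent\emph{The form $A_0$.} Drop the constraint on $\sigma$, and move the expectation over the inner weights and fields inside the logarithm. Both operations increase $\mathfrak F(A_0)$. The inner recursion \eqref{rpc} acts on each site separately. At site $i$ it starts from $\log2\cosh y+by'$, where $b=x\tau_i/2$, $y'=\beta z_i(e_\alpha^a+f_\gamma)$, and
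\[
y=h+\sqrt t\,\omega_i+\beta(\rho z_i+\kappa z_i')(e^a_\alpha+f_\gamma)+\frac{x\beta}2z_i(e_\alpha).
\]
The increments of $y$ and $y'$ along the inner tree have correlation $\rho$. Using \eqref{pde}, one checks that the recursion is solved at time $s$ by
\[
\Phi_{\zeta_{\rm in}}\Bigl(s,y+\rho b\beta^2\int_s^1\zeta_{\rm in}\Bigr)+by'+\frac{b^2\beta^2}2\int_s^1\zeta_{\rm in}.
\]
Call its value at $s=a$ by $\Psi_i$. By \eqref{rpc}, the mean of the $\theta$th power of the inner sum is a finite constant times $e^{\theta\sum_i\Psi_i}$.

The outer recursion now also acts site by site, starting from
\[
U_k(\theta)=\log\sum_{\tau_i=\pm1}e^{\tau_i(h+\beta z_i(e_\alpha))+\theta\Psi_i}.
\]
Let $\tilde\e_j$ be $\e_j$ tilted by $e^{m_j(U_j(0)-U_{j-1}(0))}$. Since $m_j\le1$, Jensen's inequality gives
\[
e^{U_{j-1}(\theta)-U_{j-1}(0)}\le\tilde\e_j\,e^{U_j(\theta)-U_j(0)}.
\]
Under the tilted expectations, the field $h+\beta z_i$ along the path is the diffusion $X$ for $\zeta_{\rm out}$, while $z'_i$ and $\omega_i$ remain independent Gaussians. Hence
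\[
\mathfrak F(A_0)\le\Phi_{\zeta_{\rm out}}(0,h)+\log\e e^{\theta\Psi}+o(1),
\]
where $\Psi$ is computed with $\zeta_{\rm in}$ in $\Phi$ and $\chi$, and with $\zeta_{\rm out}$ in $X$.

Finally, $\Psi$ has Gaussian tails uniformly in the step functions, so $\log\e e^{\theta\Psi}=\theta\e\Psi+O(\theta^2)$. Choose first $\zeta_{\rm in}$ close to $\zeta$, then $\theta$ small, and then $\zeta_{\rm out}$ close to $\zeta$ and $d$ small. This gives \eqref{goal}.
\end{proof}

\subsection{Proofs of Propositions \ref{prop1} and \ref{prop2}}

From the drift of $\Phi_s$,
\begin{equation}\label{D0}
D(a;0,0,0)=\PP+\frac{\beta^2}2\int_0^a\zeta(s)(\Gamma(s)-s)\,ds.
\end{equation}
This equals $\PP$ for $a\le q$, and by Lemma \ref{lemtop} it is less than $\PP$ for $a>q$. Lemma \ref{lemint} and compactness show that overlaps at least $q+\delta$ have exponentially small probability. If $h=0$, the symmetry $\sigma\to-\sigma$ completes the proof of Proposition \ref{prop1}. If $h>0$, we use Talagrand's positivity theorem, which states that $\e G^{\otimes2}(R(\sigma,\tau)\le q_0-\delta)$ is exponentially small; see \cite[Section 14.10]{Tal11} or \cite[Theorem 7]{Chen17}.

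We turn to Proposition \ref{prop2}. For $a\in[q_0,q]$, It\^o's formula and \eqref{susc} give
\begin{gather*}
\e\tau_0(X_a-h)=\e\Phi_a'(X_a-h)=\psi(a)+J(a),\\
\e\Phi'_a(X_1-X_a)=\beta^2a\chi(a),\qquad\e\Phi'_a\tau_0=a.
\end{gather*}
Consequently, at $\eta=x=t=0$,
\begin{align*}
\partial_\eta D&=-(\psi(a)+J(a))+\beta^2a\chi(a)+J(a)=-J(a),\\
\partial_xD&=\psi(a)+J(a)+\beta^2a\chi(a)-J(a)-\beta^2a\chi(a)=\psi(a),\\
\partial_tD&=\chi(a)/2.
\end{align*}
For all $a\in[0,1]$, the gradient of $D$ at the origin is continuous in $a$, and the second derivatives of $D$ are bounded. In view of \eqref{D0}, there exists $\delta'>0$ such that for small $\lambda$ and all $a\ge0$ within $\delta'$ of $\QQ$,
\[
D(a;\eta,x,t)\le\PP-\eta J(a)+x\psi(a)+t\chi(a)/2+\delta\lambda/2.
\]
If $h>0$, we take $\delta'<q_0$. If $h=0$, negative $a$ reduces to positive $a$ by changing the signs of $\sigma$, $x$ and $\omega$. Lemma \ref{lemint} and compactness now bound the contribution of the overlaps within $\delta'$ of $\QQ$. By Proposition \ref{prop1} and the uniform bound, the remaining overlaps have free energy at most $\PP-c(\delta')+C\sqrt\lambda$. They are negligible for small $\lambda$.\qed

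\section{Rigidity of overlaps}\label{sec5}

Ultrametricity says that a Gibbs sample far from two nearby samples has the same overlap with both. We need this for all configurations outside a set of exponentially small Gibbs measure. An extensive cost for violating ultrametricity was predicted by Franz, Parisi and Virasoro \cite{FPV93}. We prove a local form of this prediction.

\subsection{Reference configurations}

Let $H^{\rm pert}=\sum_{p\ge3}2^{-p}H^{(p)}$, where the $H^{(p)}$ are independent pure $p$-spin Hamiltonians with covariance $nR^p$. Let $G^*$ be the Gibbs measure with $H$ replaced by $H+s_nH^{\rm pert}$. Let $\tau^1,\tau^2,\dots$ be independent samples from $G^*$, and write $R_{\ell\ell'}=R(\tau^\ell,\tau^{\ell'})$.

We can choose $s_n\to0$ so that the law of $R_{12}$ converges to $\mu$ and, for all $k\ge2$ and continuous $\varphi$,
\begin{equation}\label{GG}
\e f\cdot\Bigl(k\varphi(R_{1,k+1})-\sum_{\ell=2}^k\varphi(R_{1\ell})-\int\varphi\,d\mu\Bigr)\to0,
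\end{equation}
uniformly over functions $f=f(H,\tau^1,\dots,\tau^k)$ with $|f|\le1$. Indeed, for a constant $s_n=s>0$ the model is generic. Its overlap converges in law to its Parisi measure $\mu_s$, and each $H^{(p)}(\tau^1)/n$ concentrates \cite[Section 3.7]{Pan13}. Integrating by parts in $H^{(p)}$, on which $f$ does not depend, gives the Ghirlanda-Guerra identities \eqref{GG} with $\mu_s$ for $\varphi(r)=r^p$, and then for all $\varphi$ by density. By continuity of the Parisi functional and uniqueness of $\mu$, we have $\mu_s\to\mu$ as $s\to0$. A diagonal argument provides $s_n$, which we now fix.

By Panchenko's theorem \cite{PanU}, \eqref{GG} implies that every limit of the array $(R_{\ell\ell'})$ is ultrametric. By the uniform bound, $G^*/G=e^{o(n)}$ with probability at least $1-e^{-n}$. Hence Propositions \ref{prop1} and \ref{prop2} remain true when $\tau$ is sampled from $G^*$.

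\begin{proposition}\label{prop3}
There exists $K\ge1$, depending only on $\beta$ and $h$, such that the following holds for all $\eps,d>0$. Let $\DD(\tau^1,\tau^2)$ be the set of $\sigma$ for which $a=R(\sigma,\tau^1)$ and $b=R(\sigma,\tau^2)$ satisfy
\[
|a-b|\ge K\eps,\qquad\text{or}\qquad|a-b|\ge d\ \text{ and }\ \min(|a|,|b|)\le q-K\eps.
\]
Then
\[
\lim_{c\downarrow0}\limsup_{n\to\infty}\p\bigl(R_{12}\ge q-\eps,\ G(\DD(\tau^1,\tau^2))\ge e^{-cn}\bigr)=0.
\]
\end{proposition}

\subsection{An inequality for admissible overlaps}

\begin{definition}
A triple $(r,a,b)\in[-1,1]^3$ is \emph{admissible} if for every $d>0$,
\[
\lim_{c\downarrow0}\limsup_{n\to\infty}\p\bigl(|R_{12}-r|<d,\ G(B_d)\ge e^{-cn}\bigr)>0,
\]
where $B_d=\{\sigma:|R(\sigma,\tau^1)-a|<d,\ |R(\sigma,\tau^2)-b|<d\}$.
\end{definition}

The set $\KK$ of admissible triples is closed and symmetric in $a,b$. By Proposition \ref{prop1}, it is contained in $[q_0,q]\times\QQ^2$. If $V$ is compact and disjoint from $\KK$, a finite covering shows that
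\begin{equation}\label{cover}
\lim_{c\downarrow0}\limsup_{n\to\infty}\p\Bigl(G\bigl\{\sigma:(R_{12},R(\sigma,\tau^1),R(\sigma,\tau^2))\in V\bigr\}\ge e^{-cn}\Bigr)=0.
\end{equation}
Fix $\eps>0$. Let $\KK_\eps$ be the set of $(a,b)$ such that $(r,a,b)\in\KK$ for some $r\ge q-\eps$. For $(a,b)\in\KK_\eps$, put
\[
{\rm dep}(a,b)=q-\min\{|s|:s\text{ between }a\text{ and }b\},\qquad\varrho(a)=\max\{|a-a'|:(a,a')\in\KK_\eps\}.
\]
Let $c_0=q^{-1}\int_0^q\zeta\,ds$, which is positive by \eqref{supp}.

\begin{lemma}\label{lemkey}
For any $(a,b)\in\KK_\eps$,
\[
|a-b|\bigl(c_0\,{\rm dep}(a,b)-\eps\bigr)\le\eps\bigl(\varrho(a)+\varrho(b)\bigr).
\]
\end{lemma}

\begin{proof}
Let $(r,a,b)\in\KK$ with $r\ge q-\eps$ and $a\ne b$, and fix $d>0$. We compute the mean of $H(\sigma,\tau^1-\tau^2)$ for $\sigma\in B_d$ in two ways.

Let $\phi:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. By admissibility, along a subsequence there are $c_n\to0$ with $nc_n\to\infty$ such that
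\[
f=\mathbf 1\{|R_{12}-r|<d\}\,\phi\Bigl(\frac{\log G(B_d)}{nc_n}\Bigr)
\]
satisfies $\liminf\e f>0$. We work along this subsequence and write $\hat\e[\,\cdot\,]=\e[f\,\cdot\,]/\e f$. Given the disorder and the $\tau^\ell$, sample $\sigma,\tilde\sigma$ independently from the measure on $B_d$ proportional to $e^{\sqrt t\sum_i\omega_i\sigma_i}G(\sigma)$.

The $t$-derivative of the $\hat\e$-mean of the corresponding free energy is $\hat\e(1-R(\sigma,\tilde\sigma))/2$. At $t=0$ this free energy tends to $\PP$, and for small $t>0$ it is bounded by Proposition \ref{prop2}, applied with $\tau^1$ or with $\tau^2$. By the mean value theorem and a diagonal argument, we can choose $t=t_n\to0$ such that
\begin{equation}\label{resp}
\hat\chi:=\hat\e\bigl(1-R(\sigma,\tilde\sigma)\bigr)\le\min(\chi(a),\chi(b))+d+o(1).
\end{equation}
With this choice, with $\hat\e$-probability tending to one, the conditional law of $\sigma$ is at most $e^{o(n)}G$.

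Now apply Proposition \ref{prop2} with $\eta=t=0$ and $x=\pm\lambda_0$, on finitely many intervals where $\psi$ varies by at most $\delta$. By Markov's inequality, the set of $\sigma$ with $|H(\sigma,\tau^\ell)/n-\psi(R(\sigma,\tau^\ell))|\ge3\delta$ has exponentially small $G$-measure with overwhelming probability. As $\delta$ is arbitrary and $\max|H(\sigma,\tau)|/n$ is bounded in $L^2$,
\begin{equation}\label{first}
\frac2{\beta^2n}\hat\e H(\sigma,\tau^1-\tau^2)=2\int_b^a\chi(s)\,ds+O(d)+o(1).
\end{equation}

On the other hand, by \eqref{cov}, the covariance of $H(\sigma,\tau^1-\tau^2)$ and $H(u)$ is $\frac{n\beta^2}2R(\sigma,u)R(\tau^1-\tau^2,u)$. We integrate by parts in $H$. The derivative of $f$ contributes $O(1/(nc_n))$. The laws of $\sigma$ and of $(\tau^1,\tau^2)$ contribute the remaining terms in
\begin{equation}\label{second}
\frac2{\beta^2n}\hat\e H(\sigma,\tau^1-\tau^2)=\hat\chi\,(a-b)+(1-r)(a-b)-2\hat\e R(\sigma,\tau^3)(R_{13}-R_{23})+O(d)+o(1).
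\end{equation}
By ultrametricity, we may replace $R_{13}-R_{23}$ by $(R_{13}-r)_+-(R_{23}-r)_+$ within the same error. By \eqref{GG}, for $\ell=1,2$,
\[
2\hat\e(R_{\ell3}-r)_+=\int(s-r)_+\,\mu(ds)+O(d)+o(1),\qquad\int(s-r)_+\,\mu(ds)=1-r-\chi(r)\le\eps.
\]
Let $\delta>0$. Since $\KK$ is closed, for small $d$ it does not meet the compact set of $(r',a',b')$ with $r'\ge r$, $|a'-a|\le d$ and $|b'-a|\ge\varrho(a)+\delta$. Apply \eqref{cover} to the pair $(\tau^1,\tau^3)$. With $\hat\e$-probability tending to one, $R_{13}\ge r$ implies $|R(\sigma,\tau^3)-a|\le\varrho(a)+\delta$. The same holds with $\tau^2$ and $b$. Comparing \eqref{first} and \eqref{second}, we get
\begin{equation}\label{third}
|a-b|\,\Bigl|\frac2{a-b}\int_b^a\chi\,ds-\hat\chi-\chi(r)\Bigr|\le\eps\bigl(\varrho(a)+\varrho(b)+2\delta\bigr)+O(d)+o(1).
\end{equation}

Between $a$ and $b$, the function $\chi-\min(\chi(a),\chi(b))$ is concave and nonnegative. Its average is thus at least half of its maximum, that is,
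\[
\frac2{a-b}\int_b^a\chi\,ds-\min(\chi(a),\chi(b))\ge\chi\bigl(q-{\rm dep}(a,b)\bigr)\ge\chi(q)+c_0\,{\rm dep}(a,b).
\]
The last step uses that $\zeta$ is nondecreasing. Also $\chi(r)\le\chi(q)+\eps$. Insert these bounds and \eqref{resp} into \eqref{third}, and let $n\to\infty$, $d\to0$ and $\delta\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop3}}

For $y\in\mathbb R$, let $E(y)$ be the supremum of $|a-b|$ over $(a,b)\in\KK_\eps$ with ${\rm dep}(a,b)\ge y$, where $\sup\emptyset=0$. This function is nonincreasing, and it is constant on $(-\infty,0]$. Since ${\rm dep}(a,a')\ge q-|a|\ge{\rm dep}(a,b)-|a-b|$, we have $\varrho(a)\le E({\rm dep}(a,b)-|a-b|)$, and likewise for $\varrho(b)$. Lemma \ref{lemkey} gives
\begin{equation}\label{contract}
E(y)\le\tfrac12E\bigl(y-E(y)\bigr)\qquad\text{for all }y\ge y_0:=5\eps/c_0.
\end{equation}
As $a,b\in[-q,q]$, we always have $|a-b|\le2\,{\rm dep}(a,b)$. So $E(0)\le\max(2y_0,E(0)/2)$, which yields $E(0)\le2y_0$ and $E(y_0)\le y_0$. Put $y_{k+1}=y_k+2^{-k}y_0$. If $E(y_k)\le2^{-k}y_0$, then $y_{k+1}-E(y_{k+1})\ge y_k$, and \eqref{contract} gives $E(y_{k+1})\le2^{-k-1}y_0$. By induction, $E(3y_0)=0$.

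With $K=15/c_0$, the triples with $r\ge q-\eps$ that appear in Proposition \ref{prop3} therefore form a compact set disjoint from $\KK$. The assertion follows from \eqref{cover}.\qed

\section{Proof of Theorem \ref{thm1}}\label{sec6}

We first fix a small $\eps$, then take $\eta$ small depending on $\eps$, and finally let $n\to\infty$. The constants $C,c_2,c_3,c_4,c_5,\gamma$ below depend only on $\beta$ and $h$, and $C$ may change from line to line. The constants $p$ and $c_1$ may depend on $\eps$, but not on $\eta$. Set
\[
\bar q=\frac{q_0+q}2,\qquad r=q-\frac\eps2,\qquad a_*=q-(K+1)\eps,\qquad d=\eps^3,\qquad L=\lceil1/d\rceil.
\]
By \eqref{supp}, $J(\bar q)>0$ and $r\in{\rm supp}\,\mu$.

\subsection{Step I: One candidate}

Call $\vec\tau=(\tau^1,\dots,\tau^{2L})$ \emph{regular} if $|R_{\ell\ell'}-q|<d$ for all $\ell<\ell'\le L$ and $|R_{\ell\ell'}-r|<d$ for all other pairs $\ell<\ell'$. Put
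\[
m=\frac1L\sum_{\ell\le L}\tau^\ell,\qquad w=m-\frac1L\sum_{\ell>L}\tau^\ell,
\]
and define the sets
\begin{align*}
\CC&=\bigl\{\sigma:|R(\sigma,\tau^\ell)-q|<d\text{ for }\ell\le L,\ |R(\sigma,\tau^\ell)-r|<d\text{ for }\ell>L\bigr\},\\
\St&=\bigl\{\sigma:|R(\sigma,m)-a_*|\le\eps\bigr\},\qquad
\NN=\bigl\{\sigma:\max_\ell|R(\sigma,\tau^\ell)|\ge\bar q\bigr\},\qquad\DD=\bigcup_{\ell\ne\ell'}\DD(\tau^\ell,\tau^{\ell'}).
\end{align*}
For regular $\vec\tau$, we have $|\|m\|^2-q|\le2d$ and $|\|w\|^2-\eps/2|\le6d$. Furthermore,
\begin{align}
R(\sigma,m)\ge q-d\ \text{ and }\ R(\sigma,w)\ge\eps/2-2d&\qquad\text{on }\CC,\label{onC}\\
|R(\sigma,\tau^1)-a_*|\le2\eps\ \text{ and }\ |R(\sigma,w)|\le2d&\qquad\text{on }\St\setminus\DD,\label{onS}\\
|R(\sigma,w)|\le d&\qquad\text{outside }\DD\cup\NN.\label{far}
\end{align}
Here \eqref{onC} and \eqref{far} are immediate from the definitions. For $\sigma\in\St\setminus\DD$, some $\ell\le L$ satisfies $0<a_*-(K+1)\eps\le R(\sigma,\tau^\ell)\le q-K\eps$. All the other overlaps $R(\sigma,\tau^{\ell'})$ are then within $d$ of this one, which gives \eqref{onS}.

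\begin{lemma}\label{lemreg}
There exists $p>0$ such that for large $n$, with probability at least $p$, a sample $\vec\tau$ from $(G^*)^{\otimes2L}$ is regular and satisfies $G^*(\CC)\ge p$.
\end{lemma}

\begin{proof}
It suffices to bound from below the probability of the same overlap pattern with $L+1$ replicas in the first group. We pass to a limiting array and add replicas one at a time, using \eqref{GG} and ultrametricity. Given $k$ replicas with mutual overlaps above $q-d$, the next one has overlap above $q-d$ with all of them with probability at least $\mu((q-d,q])>0$. This builds the first group.

Now suppose that $k$ replicas have mutual overlaps above $r-d$ and form $j$ classes for the relation $R\ge r+d$. The next replica has overlap above $r-d$ with all of them with probability $1-\mu([0,r-d])/k$. It joins one of the classes with probability $1-j\mu([0,r+d))/k$. So all of its overlaps lie in $(r-d,r+d)$ with probability at least $\mu((r-d,r+d))/k>0$.
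\end{proof}

Let $H_0,H_1,H_2$ be independent copies of the SK Hamiltonian, and write
\[
H=\sqrt{1-\eta}\,H_0+\sqrt\eta\,H_1,\qquad H^\circ=\sqrt{1-\eta}\,H_0+\sqrt\eta\,H_2.
\]
The symbols $F$ and $G$ continue to refer to $H$, and $G^\circ$ is the Gibbs measure of $H^\circ$. A \emph{candidate} is a sample $\vec\tau$ from the perturbed measure $(G^*)^{\otimes2L}$ built from $H^\circ$. It is independent of $H_1$. We call it \emph{good} if it is regular and, conditionally on $(H_0,\vec\tau)$, the following hold simultaneously with probability at least $3/4$:
\begin{align}
F(\CC)&\ge\PP-\eta J(q)-\eps\eta,\label{g1}\\
F(\St\setminus\DD)&\le\PP-\eta J(q)+C\eps\eta,\label{g2}\\
F(\DD)&\le\PP-c_1,\label{g3}\\
G(\DD\cup\NN)&\le e^{-c_2\eta n},\qquad c_2:=J(\bar q)/2.\label{g4}
\end{align}

\begin{lemma}\label{lemgood}
There exist $C$ and $c_1>0$ such that for small $\eta$ and large $n$, a candidate is good with probability at least $p/2$.
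\end{lemma}

\begin{proof}
By Markov's inequality, it suffices to show that with probability at most $p/8$, the event of Lemma \ref{lemreg} occurs and one of \eqref{g1}--\eqref{g4} fails. We have $H=\rho H^\circ+\kappa H'$, where $\rho=1-\eta$, $\kappa^2=2\eta-\eta^2$, and $H'$ is a copy of $H$ independent of $(H^\circ,\vec\tau)$. So the results of Sections \ref{sec4} and \ref{sec5} apply with $H^\circ$ as the reference Hamiltonian.

By Proposition \ref{prop3}, there is $c_1>0$ such that with probability at most $p/10$, $\vec\tau$ is regular and $G^\circ(\DD)\ge e^{-2c_1n}$. For small $\eta$, the uniform bound then gives \eqref{g3}. All the other exceptional events in this proof have probability $o(1)$. Proposition \ref{prop2} with $x=t=0$, $\delta=\eps$ and $I=[a_*-2\eps,a_*+2\eps]$ gives \eqref{g2}, by \eqref{onS}. With $I=\pm[\bar q,1]$, it gives $F(\NN)\le\PP-\eta J(\bar q)+2\eps\eta$. Together with \eqref{g3}, this yields \eqref{g4}.

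It remains to prove \eqref{g1}. The Parisi formula is differentiable in $\beta$, with $\beta\partial_\beta\PP=J(1)$ \cite{Pan08}. Hence $\{H^\circ/n>J(1)+\eps/4\}$ has exponentially small $G^\circ$-measure. Let $\CC'$ be $\CC$ minus this set, so that $G^\circ(\CC')\ge e^{-o(n)}$, and let $\nu=G^\circ(\,\cdot\,|\CC')$. Then
\[
F(\CC)\ge\PP-\eta\Bigl(J(1)+\frac\eps4\Bigr)+\frac1n\log\int e^{\kappa H'}d\nu-o(1).
\]
Given $\nu$, the logarithmic term concentrates around its mean, which equals
\[
\frac{\beta^2}4\int_0^{\kappa^2}\e_{H'}\bigl\la1-R(\sigma,\tilde\sigma)^2\bigr\ra_s\,ds,
\]
where $\la\cdot\ra_s$ refers to $\nu$ tilted by $e^{\sqrt sH'}$. By Proposition \ref{prop1} and the uniform bound, $\la\mathbf 1\{|R|>q+d\}\ra_s\le e^{-c(d)n+C\kappa n+o(n)}$, which tends to zero for small $\eta$. The mean is therefore at least $\kappa^2\beta^2(1-(q+d)^2)/4-o(1)$. Since $J(1)-J(q)=\beta^2(1-q^2)/2$, this is at least $\eta(J(1)-J(q))-\eps\eta/2$, and \eqref{g1} follows.
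\end{proof}

\subsection{Step II: Many candidates}

We now generate candidates $\vec\tau_1,\vec\tau_2,\dots$ with the same $H_0$ and with independent copies of $(H_2,H^{\rm pert})$. They are i.i.d.\ given $H_0$. We mark the objects attached to $\vec\tau_j$ with the index $j$.

Condition on $H_0$ and on a good $\vec\tau_j$. For $j'\ne j$, the Hamiltonian $H^\circ_{j'}$ has the same conditional law as $H$. By \eqref{g4}, the median of $\log G^\circ_{j'}(\DD_j\cup\NN_j)$ is at most $-c_2\eta n$. This is a $\beta\sqrt{2\eta n}$-Lipschitz function of the Gaussian coefficients of $H_2$. It thus exceeds $-c_2\eta n/2$ with probability at most $\exp(-c_2^2\eta n/16\beta^2)$. Consequently, there is $\gamma>0$, depending only on $\beta$ and $h$, such that for large $n$ some replica of $\vec\tau_{j'}$ lies in $\DD_j\cup\NN_j$ with conditional probability at most $e^{-7\gamma\eta n}$.

Let $M_0=\lceil e^{\gamma\eta n}\rceil$ and generate $M_0^3$ candidates. By Lemma \ref{lemgood}, $\p(\text{good}\,|H_0)\ge p/4$ with probability at least $p/4$. By the law of large numbers and a union bound over pairs, with probability at least $p/5$ there are $M_0^2$ good candidates such that
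\begin{equation}\label{sep}
\text{no replica of }\vec\tau_{j'}\text{ lies in }\DD_j\cup\NN_j\text{ for any }j\ne j'.
\end{equation}
We condition on $H_0$ and on such a family, and split the family into $M_0$ groups of size $M_0$. The Hamiltonian $H_1$ has not been revealed. By \eqref{far} and \eqref{sep},
\begin{equation}\label{orth}
R(m^j,m^{j'})\le\bar q,\qquad|R(w^j,m^{j'})|\le d,\qquad|R(w^j,w^{j'})|\le2d\qquad(j\ne j').
\end{equation}

\subsection{Step III: Creation of a barrier}

By \eqref{cov}, $H_1(m^j,w^j)$ has variance $nv_j$ with $\eps/C\le v_j\le C\eps$. Let $y_j=H_1(m^j,w^j)/\sqrt{nv_j}$. By \eqref{cov} and \eqref{orth}, these standard Gaussian variables have pairwise correlations at most $\vartheta:=C\eps^2$. We can write
\begin{equation}\label{spike}
H(\sigma)=H_j^\perp(\sigma)+\sqrt{\eta n}\,y_jS_j(\sigma),\qquad S_j(\sigma)=\frac{\beta^2}{2\sqrt{v_j}}R(\sigma,m^j)R(\sigma,w^j),
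\end{equation}
where $H_j^\perp$ is independent of $y_j$. By \eqref{onC} and \eqref{onS},
\begin{equation}\label{S}
S_j\ge\sqrt\eps/C\ \text{ on }\CC_j,\qquad|S_j|\le C\eps\ \text{ on }\St_j\setminus\DD_j,\qquad|S_j|\le C\ \text{ everywhere}.
\end{equation}

Since $\vec\tau_j$ is good and $\p(|y_j|>2)<1/4$, with probability at least $1/2$ the Hamiltonian $H_j^\perp$ satisfies \eqref{g1}--\eqref{g3} up to errors $Cn^{-1/2}$. Put $\lambda=\sqrt{\gamma\eta n}$. Let $E_j$ be the intersection of this event with $\{\lambda\le y_j\le\lambda+1\}$. On $E_j$, \eqref{spike} and \eqref{S} give, for some $c_3>0$,
\begin{equation}\label{barrier}
F(\CC_j)\ge\PP-\eta J(q)+(c_3\sqrt\eps-C\eps)\eta,\qquad F(\St_j)\le\PP-\eta J(q)+C\eps\eta.
\end{equation}
In the second bound we used that $F(\DD_j)\le\PP-c_1+C\eta$, which is negligible for small $\eta$.

To realize \eqref{barrier}, we combine the second moment method with concentration, in the manner of Frieze \cite{Fri90}. For $j\ne j'$,
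\[
\p(E_j)=e^{-\lambda^2/2+o(n)},\qquad\p(E_j\cap E_{j'})\le\p(y_j+y_{j'}\ge2\lambda)\le e^{-(1-\vartheta)\lambda^2}.
\]
As $M_0\ge e^{\lambda^2}$, the union of the $E_j$ over one group has probability at least
\[
\frac{M_0^2e^{-\lambda^2-o(n)}}{M_0e^{-\lambda^2/2}+M_0^2e^{-(1-\vartheta)\lambda^2}}\ge e^{-\vartheta\lambda^2-o(n)}.
\]
By the Gaussian isoperimetric inequality, with probability $1-o(1)$ the coefficient vector of $H_1$ is within Euclidean distance $2\lambda\sqrt\vartheta$ of this union. A displacement of that size changes every $H(\sigma)/n$ by at most
\[
\beta\sqrt{\eta/n}\cdot2\lambda\sqrt\vartheta\le C\eps\eta.
\]
So, after increasing $C$, each group contains a candidate satisfying \eqref{barrier} with probability $1-o(1)$, uniformly over the groups. By Markov's inequality, with probability $1-o(1)$ at least $M_0/2$ groups do.

\subsection{Step IV: Completion of the proof}

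Take $\eps$ so small that $C\eps\le c_3\sqrt\eps/8$ in \eqref{barrier} and $c_3\sqrt\eps\le J(q)$, and set
\[
F_*=\PP-\eta J(q)+c_3\sqrt\eps\,\eta/2.
\]
By \eqref{onC}, $\CC_j\subseteq\{R(\sigma,m^j)\ge a_*+\eps\}$. We have thus shown that with probability at least $p/6$, there are at least $M_0/2$ vectors $m^j$ with $\|m^j\|^2\le q+2d$ and $R(m^j,m^{j'})\le\bar q$ that satisfy \eqref{core} and \eqref{strip} with $c=c_3\sqrt\eps/4$. The existence of such vectors is a property of $H$ alone. By isoperimetry once more, for some $c>0$ independent of $\eta$, with probability at least $1-e^{-c\eta^2n}$ the function $H/n$ is uniformly within $c_3\sqrt\eps\,\eta/8$ of one having this property. On that event, \eqref{core} and \eqref{strip} hold with the constant $c_3\sqrt\eps/8$.

It remains to check \eqref{meet}. Let $U$ be the set there, which we may assume is nonempty, and let $u$ be the barycenter of $G(\,\cdot\,|U)$. Then $R(u,m^j+m^{j'})\ge2(a_*-\eps)$. Since $2q^2/(q+\bar q)>q$, the Cauchy-Schwarz inequality gives, for small $\eps$,
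\[
\|u\|^2\ge\frac{2(a_*-\eps)^2}{q+2d+\bar q}\ge q+2c_4
\]
with $c_4>0$. As $\|u\|^2$ is the mean overlap of two samples from $G(\,\cdot\,|U)$,
\[
c_4\,G(U)^2\le G^{\otimes2}\bigl(R(\sigma,\tau)\ge q+c_4\bigr).
\]
By Proposition \ref{prop1}, with overwhelming probability all such sets $U$ satisfy $F(U)\le\PP-2c_5$ for some $c_5>0$. For small $\eta$, this is at most $F_*-c_5$.

Finally, $\PP-\beta^2\eta\le F_*\le\PP$. Replacing $\eta$ by $\eta/\beta^2$ and decreasing $c$ completes the proof of Theorem \ref{thm1}.\qed

{\footnotesize
\begin{thebibliography}{99}

\bibitem{AT78} J.~R.~L. de Almeida and D.~J. Thouless. Stability of the Sherrington-Kirkpatrick solution of a spin glass model. \emph{J. Phys. A}, 11, 1978.

\bibitem{ABM04} T.~Aspelmeier, A.~J. Bray, and M.~A. Moore. Complexity of Ising spin glasses. \emph{Phys. Rev. Lett.}, 92, 2004.

\bibitem{AC15} A.~Auffinger and W.-K. Chen. The Parisi formula has a unique minimizer. \emph{Comm. Math. Phys.}, 335, 2015.

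\bibitem{BAR26} A.~S. Bandeira, A.~El Alaoui, and A.~R\"odder. Mixing of Glauber dynamics on high overlap Gibbs measures. arXiv:2607.06813.

\bibitem{BAJ18} G.~Ben Arous and A.~Jagannath. Spectral gap estimates in mean field spin glasses. \emph{Comm. Math. Phys.}, 361, 2018.

\bibitem{Bol14} E.~Bolthausen. An iterative construction of solutions of the TAP equations for the Sherrington-Kirkpatrick model. \emph{Comm. Math. Phys.}, 325, 2014.

\bibitem{BM80} A.~J. Bray and M.~A. Moore. Metastable states in spin glasses. \emph{J. Phys. C}, 13, 1980.

\bibitem{Cha14} S.~Chatterjee. \emph{Superconcentration and Related Topics}. Springer, 2014.

\bibitem{Chen17} W.-K. Chen. Variational representations for the Parisi functional and the two-dimensional Guerra-Talagrand bound. \emph{Ann. Probab.}, 45, 2017.

\bibitem{CHL18} W.-K. Chen, M.~Handschy, and G.~Lerman. On the energy landscape of the mixed even $p$-spin model. \emph{Probab. Theory Related Fields}, 171, 2018.

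\bibitem{CPS} W.-K. Chen, D.~Panchenko, and E.~Subag. The generalized TAP free energy. \emph{Comm. Pure Appl. Math.}, 76, 2023. arXiv:1812.05066.

\bibitem{CT21} W.-K. Chen and S.~Tang. On convergence of the cavity and Bolthausen's TAP iterations to the local magnetization. \emph{Comm. Math. Phys.}, 386, 2021.

\bibitem{DGZ} Y.~Dandi, D.~Gamarnik, and L.~Zdeborov\'a. Maximally-stable local optima in random graphs and spin glasses: phase transitions and universality. Preprint, 2023.

\bibitem{FP95} S.~Franz and G.~Parisi. Recipes for metastable states in spin glasses. \emph{J. Physique I}, 5, 1995.

\bibitem{FPV93} S.~Franz, G.~Parisi, and M.~A. Virasoro. Free-energy cost for ultrametricity violations in spin glasses. \emph{Europhys. Lett.}, 22, 1993.

\bibitem{Fri90} A.~M. Frieze. On the independence number of random graphs. \emph{Discrete Math.}, 81, 1990.

\bibitem{Gue03} F.~Guerra. Broken replica symmetry bounds in the mean field spin glass model. \emph{Comm. Math. Phys.}, 233, 2003.

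\bibitem{KR80} S.~Karlin and Y.~Rinott. Classes of orderings of measures and related correlation inequalities I. \emph{J. Multivariate Anal.}, 10, 1980.

\bibitem{KN26} S.~Kusuoka and S.~Nakajima. A quantitative replica-symmetric bound for Sherrington-Kirkpatrick model in the entire de Almeida-Thouless region. arXiv:2608.23413.

\bibitem{LopAT} P.~Lopatto. Replica symmetry up to the de Almeida-Thouless line in the Sherrington-Kirkpatrick model. arXiv:2604.11921.

\bibitem{Lop0} P.~Lopatto. Full replica symmetry breaking in the Sherrington-Kirkpatrick model. arXiv:2607.11756.

\bibitem{Loph} P.~Lopatto. Parisi measure of the Sherrington-Kirkpatrick model with external field. arXiv:2610.00127.

\bibitem{MSS} D.~Minzer, A.~Sah, and M.~Sawhney. On perfectly friendly bisections of random graphs. \emph{Ann. Probab.}, 52, 2024.

\bibitem{Mon08} A.~Montanari. Estimating random variables from random sparse observations. \emph{Eur. Trans. Telecommun.}, 19, 2008.

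\bibitem{OAhigh} OpenAI. Cutoff throughout the high-temperature Sherrington-Kirkpatrick phase; Critical mixing in the Sherrington-Kirkpatrick model. Preprints, github.com/openai/math, 2026.

\bibitem{OAlow} OpenAI. Stretched-exponential barriers for typical SK initial states; A typical-start upper bound for low-temperature SK Glauber dynamics. Preprints, github.com/openai/math, 2026.

\bibitem{Pan08} D.~Panchenko. On differentiability of the Parisi formula. \emph{Electron. Commun. Probab.}, 13, 2008.

\bibitem{PanU} D.~Panchenko. The Parisi ultrametricity conjecture. \emph{Ann. of Math.}, 177, 2013.

\bibitem{Pan13} D.~Panchenko. \emph{The Sherrington-Kirkpatrick Model}. Springer, 2013.

\bibitem{RT12} P.~Raghavendra and N.~Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. \emph{Proc. SODA}, 2012.

\bibitem{RM89} G.~J. Rodgers and M.~A. Moore. Distribution of barrier heights in infinite-range spin glass models. \emph{J. Phys. A}, 22, 1989.

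\bibitem{Sel25} M.~Sellke. Exponentially slow mixing of the low temperature SK model. arXiv:2511.22621.

\bibitem{Tal11} M.~Talagrand. \emph{Mean Field Models for Spin Glasses}, Volumes I and II. Springer, 2011.

\bibitem{TAP} D.~J. Thouless, P.~W. Anderson, and R.~G. Palmer. Solution of `Solvable model of a spin glass'. \emph{Philos. Mag.}, 35, 1977.

\bibitem{Ton02} F.~L. Toninelli. About the Almeida-Thouless transition line in the Sherrington-Kirkpatrick mean-field spin glass model. \emph{Europhys. Lett.}, 60, 2002.

\end{thebibliography}}

\end{document}
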